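\documentclass[12pt,draftcls,journal,onecolumn]{IEEEtran}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\ord}{{\mathrm{ord}}}
\newcommand{\tr}{{\mathrm{Tr}}}
\newcommand{\gf}{{\mathrm{GF}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\ev}{{\mathrm{ev}}}
\newcommand{\C}{{\mathcal{C}}}
\newcommand{\A}{{\mathcal{A}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\ba}{{\mathbf{a}}}
\newcommand{\bh}{{\mathbf{h}}}
\newcommand{\bw}{{\mathbf{w}}}
\newcommand{\bzero}{{\mathbf{0}}}

\begin{document}

\title{Linear codes with exponentially large lists beyond the Johnson radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Johnson bound gives a radius up to which every code with a given minimum distance can be list decoded. For nonlinear codes this radius cannot be increased, and the same has been conjectured for linear codes. Let $q$ be a prime power and $0<\delta<1-1/q$. In this paper we prove the conjecture for all $q$ and $\delta$, with lists of exponential size. For every $\rho$ larger than the Johnson radius and every large $n$, there is a linear code of length $n$ over $\gf(q)$ with relative distance at least $\delta$ which has $2^{\Omega(n)}$ codewords in one ball of radius $\rho n$. These codes can be chosen to meet the Gilbert--Varshamov bound. The corresponding results for list recovery and for MDS codes are also proved. The main tools are two upper bounds on cyclotomic coset leaders and a family of codes obtained by iterating a linearized trinomial.
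\end{abstract}

\begin{IEEEkeywords}
Coset leader, Johnson bound, linear code, list decoding, list recovery.
\end{IEEEkeywords}

\section{Introduction}\label{sec-intro}

Let $q$ be a power of a prime $p$. A \emph{linear code} of length $n$ over $\gf(q)$ is a subspace $\C$ of $\gf(q)^n$. If its dimension is $k$ and its minimum Hamming distance is $d$, then $k/n$ is its \emph{rate} and $d/n$ is its \emph{relative distance}. It is \emph{MDS} if $d=n-k+1$. In \emph{list decoding} one is given a vector of $\gf(q)^n$ and has to output all codewords within distance $\rho n$ of it. This can be done efficiently only if the number of these codewords is small.

Let $\Lambda_q(n,\delta,\rho)$ denote the largest number of codewords that a linear code of length $n$ over $\gf(q)$ with relative distance at least $\delta$ can have in a Hamming ball of radius $\rho n$. Put $\theta=1-1/q$. For $0<\delta<\theta$, the \emph{Johnson radius} is
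$$
J_q(\delta)=\theta\left(1-\sqrt{1-\delta/\theta}\right).
$$
The Johnson bound \cite{Johnson} shows that $\Lambda_q(n,\delta,\rho)$ is bounded independently of $n$ if $\rho<J_q(\delta)$. Its proof does not use linearity. This leads to the following question: does linearity guarantee small lists at some radius larger than $J_q(\delta)$?

Goldreich, Rubinfeld and Sudan \cite{GRS} showed by random coding that a nonlinear code can have exponentially many codewords in a ball of relative radius slightly above $J_q(\delta)$. Their argument does not apply to linear codes, since the span of exponentially many random vectors is the whole space. Guruswami, H{\aa}stad, Sudan and Zuckerman \cite{GHSZ} conjectured that for binary linear codes, too, no polynomial bound on the list size holds beyond the Johnson radius, whatever the value of $\delta$. An account of the problem is given in \cite[Chapter 4]{Gur04}.

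Justesen and H{\o}holdt \cite{JH} proved tightness results for MDS codes and lists of constant size. Guruswami \cite{Gur02} proved that the Johnson radius is tight for binary linear codes and lists of arbitrarily large constant size. He also obtained superpolynomial lists near the Johnson radius for $\delta$ close to $1/2$. The latter result depended on a number-theoretic conjecture, which was removed by Guruswami and Shparlinski \cite{GS}. For Reed--Solomon codes, superpolynomial lists were found by Guruswami and Rudra \cite{GR} for list recovery, and by Ben-Sasson, Kopparty and Radhakrishnan \cite{BKR} at vanishing rate. None of these lists is exponential in the length.

Exponential lists inside the minimum distance have been obtained from algebraic geometry codes. Ashikhmin, Barg and Vl\u{a}du\c{t} \cite{ABV} constructed linear codes with exponentially many codewords of minimum weight. Dumer, Micciancio and Sudan \cite{DMS} obtained exponential lists at radius $\gamma d$ for every $\gamma>2/3$ over large fields. For every $\gamma>1/2$ they obtained lists of size $2^{n^{\Omega(1)}}$, in codes of vanishing relative distance. Since $J_q(\delta)/\delta\to1/2$ as $\delta\to0$, the factor $2/3$ falls short of the Johnson radius. To the best of our knowledge, exponential lists at radii arbitrarily close to $J_q(\delta)$ were not known for any pair $(q,\delta)$. Table~\ref{table1} compares these results with ours.

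\begin{table}[h]
\caption{\rm Large lists in codes of length $n$ and relative distance $\delta$.}\label{table1}
\begin{center}
\begin{tabular}{cccccc}\hline
reference & linear & $q$ & $\delta$ & relative radius & list size\\\hline
\cite{GRS} & no & all & all & $J_q(\delta)+\epsilon$ & $2^{\Omega(n)}$\\\hline
\cite{Gur02} & yes & $2$ & all & $J_2(\delta)+\epsilon$ & any constant\\\hline
\cite{Gur02,GS} & yes & $2$ & near $1/2$ & near $J_2(\delta)$ & superpolynomial\\\hline
\cite{DMS} & yes & all & $o(1)$ & $(1/2+\epsilon)\delta$ & $2^{n^{\Omega(1)}}$\\\hline
\cite{DMS} & yes & large & small & $(2/3+\epsilon)\delta$ & $2^{\Omega(n)}$\\\hline
this paper & yes & all & all & $J_q(\delta)+\epsilon$ & $2^{\Omega(n)}$\\\hline
\end{tabular}
\end{center}
\end{table}

The first objective of this paper is to answer the question above. We prove that for every $q$ and every $0<\delta<\theta$,
$$
\Lambda_q(n,\delta,\rho)=2^{\Omega(n)}\quad\text{whenever }\rho>J_q(\delta).
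$$
Thus the list size passes from bounded to exponential exactly at the Johnson radius. The second objective is to prove the same for list recovery and for MDS codes.

Our starting point is the method of Wang, Sun and Ding \cite[Section III]{WSD}. In their work on negacyclic BCH codes, they found the largest coset leaders with a prescribed digit sum by comparing cyclic shifts of the digits. In the extremal case the exceptional digits are evenly spaced. We apply this idea to integers with a small digit sum and use it to lower the degree of power sums of codewords.

Several other ideas are borrowed. Concatenating outer codewords whose entries lie in a multiplicative subgroup is the scheme of \cite{Gur02,GS}. Expanding a product of traces into Frobenius twists of small degree is due to Randriambololona \cite{Rand}, in degree two. The trinomial in Section~\ref{sec-outer} defines a Drinfeld module of the kind used for the towers in \cite{BBGS,Gekeler}, and the reciprocals of its torsion points are Eisenstein series of weight one \cite{Goss}. The scheme of \cite{Gur02,GS} requires high powers of codewords. Over $\gf(Q)$, the usual Riemann--Roch estimates control only powers up to about $\sqrt Q$ in an asymptotically good family, because of the Drinfeld--Vl\u{a}du\c{t} bound \cite{DV}. We avoid this barrier by estimating the dimension with a group algebra.

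The paper proceeds as follows. Section~\ref{sec-prelim} fixes notation and collects known results. Section~\ref{sec-leaders} proves the two bounds on coset leaders. Sections~\ref{sec-outer} and~\ref{sec-roots} construct the outer codes. Section~\ref{sec-lists} contains the main theorems, and Section~\ref{sec-final} gives a summary.

\section{Preliminaries}\label{sec-prelim}

This section collects the notation and the standard facts on which the later sections rely.

\subsection{Notation}

The following notation is used throughout.
\begin{itemize}
\item $p$ is a prime, $q$ is a power of $p$, and $\F$ is the algebraic closure of $\gf(p)$.
\item $[u,v]$ is the set of integers $i$ with $u\le i\le v$.
\item $\ord_\ell(p)$ is the multiplicative order of $p$ modulo $\ell$.
\item $H_q$ is the $q$-ary entropy function.
\item For a vector $\ba=(a_x)$ and an integer $e\ge0$, we write $\ba^e=(a_x^e)$, where $0^0=1$.
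\item For a probability distribution $\mu$ on $\gf(q)$, we write $\|\mu\|^2=\sum_{v}\mu(v)^2$. A vector of length $n$ has \emph{composition} $\mu$ if each $v\in\gf(q)$ occurs in it exactly $\mu(v)n$ times.
\end{itemize}

\subsection{Some bounds for codes}

Let $1\le L<q$. In \emph{list recovery} one is given subsets $S_1,\ldots,S_n$ of $\gf(q)$ of size $L$. A vector $(c_1,\ldots,c_n)$ is \emph{$\rho$-close} to these sets if $c_i\notin S_i$ for at most $\rho n$ indices $i$. The case $L=1$ is list decoding. Define
$$
\Delta_{q,L}(\rho)=1-\frac{(1-\rho)^2}{L}-\frac{\rho^2}{q-L}.
$$
This function is concave. It increases for $0\le\rho\le1-L/q$, and its maximum is $\theta$. Moreover,
\begin{equation}\label{eq-Delta}
\Delta_{q,1}(\rho)=\theta\left(1-(1-\rho/\theta)^2\right),\qquad\Delta_{q,1}(J_q(\delta))=\delta.
\end{equation}
We recall the Johnson bound together with its short proof.

\begin{lemma}\label{lem-Johnson}
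Let $0\le\rho\le1-L/q$ and $\delta>\Delta_{q,L}(\rho)$. A code over $\gf(q)$ with relative distance at least $\delta$ has at most $\delta/(\delta-\Delta_{q,L}(\rho))$ codewords that are $\rho$-close to given sets $S_1,\ldots,S_n$ of size $L$.
\end{lemma}

\begin{proof}
Suppose there are $M\ge1$ such codewords. Let $\mu_i$ be the distribution of their $i$-th entries, and put $\rho_i=1-\mu_i(S_i)$. By the Cauchy--Schwarz inequality, $1-\|\mu_i\|^2\le\Delta_{q,L}(\rho_i)$. Averaging the distance over all $M^2$ ordered pairs, we get
$$
\left(1-\frac1M\right)\delta n\le\sum_{i=1}^n\left(1-\|\mu_i\|^2\right)\le\sum_{i=1}^n\Delta_{q,L}(\rho_i)\le n\Delta_{q,L}(\rho).
$$
Solving for $M$ gives the bound.
\end{proof}

The next lemma is the classical argument of Gilbert and Varshamov.

\begin{lemma}\label{lem-super}
Let $\C$ be a linear code of length $n$ over $\gf(q)$ with minimum distance at least $d=\lceil\delta n\rceil$, where $0<\delta\le\theta$.
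\begin{itemize}
\item[(a)] $\C$ is contained in a linear code with minimum distance at least $d$ and rate at least $1-H_q(\delta)$.
\item[(b)] If $q\ge2^n$, then $\C$ is contained in an MDS code of dimension $n-d+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Enlarge $\C$ to a maximal linear code $\C'$ with minimum distance at least $d$. Every vector is then within distance $d-1$ of $\C'$, since otherwise it could be adjoined. A ball of radius $d-1$ has at most $q^{H_q(\delta)n}$ elements, which proves (a).

For $T\subseteq[1,n]$ with $|T|=d-1$, let $E_T$ be the space of vectors supported in $T$. The spaces $\C'+E_T$ cover $\gf(q)^n$, and there are fewer than $2^n$ of them. If $q\ge2^n$, counting elements shows that they cannot all be proper subspaces. Hence $\dim\C'\ge n-d+1$, and (b) follows from the Singleton bound.
\end{proof}

\subsection{Some known results}

The first result is due to Erd\H{o}s and Murty.

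\begin{lemma}\cite{EM}\label{lem-EM}
Let $\epsilon(x)$ be a function that tends to $0$ as $x\to\infty$. Then all but $o(x/\log x)$ primes $\ell\le x$ satisfy $\ord_\ell(p)\ge\ell^{1/2+\epsilon(\ell)}$. In particular, $\ord_\ell(p)/\sqrt\ell$ is unbounded as $\ell$ runs over the primes different from $p$.
\end{lemma}

The second result underlies the normal basis criterion for $p$-extensions \cite{CO}.

\begin{lemma}\label{lem-pgroup}
Let $P$ be a finite $p$-group, and let $\Phi:P\to\F$ satisfy $\sum_{\pi\in P}\Phi(\pi)\ne0$. Then the matrix $(\Phi(\sigma\pi))_{\sigma,\pi\in P}$ is invertible.
\end{lemma}

\begin{proof}
The augmentation ideal of the group algebra $\F[P]$ is nilpotent, so $\sum_\pi\Phi(\pi)\pi$ is a unit. The matrix of left multiplication by this unit is $(\Phi(\sigma\pi^{-1}))_{\sigma,\pi}$. It differs from the given matrix by a permutation of the columns.
\end{proof}

\subsection{Cyclotomic cosets and digit sums}

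Let $b$ and $M$ be coprime positive integers. The \emph{$b$-cyclotomic coset} of $e$ modulo $M$ is the set of residues $eb^i\bmod M$ with $i\ge0$, taken in $[0,M-1]$. Its least element is its \emph{coset leader}. If $e=\sum_{i=0}^{r-1}e_ib^i$ with $e_i\in[0,b-1]$, the \emph{$b$-weight} of $e$ is $w_b(e)=\sum_ie_i$. Multiplication by $b$ modulo $b^r-1$ shifts the digits $e_0,\ldots,e_{r-1}$ cyclically.

\section{Two upper bounds on coset leaders}\label{sec-leaders}

In this section we show that, in two situations, coset leaders are much smaller than the modulus. The first bound comes from the spacing argument of \cite{WSD}.

\begin{lemma}\label{lem-weight}
Let $b\ge2$, $1\le e\le b^r-2$ and $w_b(e)\le s$. Then the leader of the $b$-cyclotomic coset of $e$ modulo $b^r-1$ is at most $s\,b^{\,r-r/s}$.
\end{lemma}

\begin{proof}
At most $s$ digits of $e$ are nonzero. Going around the cycle of $r$ positions, the distances from each nonzero digit to the next one add up to $r$. Hence one of these distances is at least $r/s$. Shift the digits so that the nonzero digit at the end of this gap is in position $0$. All nonzero digits are then in positions at most $r-r/s$, and their sum is at most $s$.
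\end{proof}

The second bound concerns all cosets modulo a suitable prime. It follows from a standard estimate of Gauss sums.

\begin{lemma}\label{lem-prime}
For every $0<\eta<1/2$ there is a prime $\ell\ne p$ such that every $p$-cyclotomic coset modulo $\ell$ has leader at most $\eta\ell$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-EM} there is a prime $\ell\ge2/\eta$ with $\ell\neq p$ and $h=\ord_\ell(p)>4\sqrt\ell/\eta$. Put $u=\lfloor\eta\ell/2\rfloor$. Then $u\ge\eta\ell/4$, and so $uh>\ell^{3/2}$. Let $H$ be the group generated by $p$ modulo $\ell$. For $t\in[0,\ell-1]$ put
$$
A(t)=\sum_{v=1}^{u}e^{2\pi itv/\ell},\qquad\Gamma(t)=\sum_{g\in H}e^{-2\pi itg/\ell}.
$$
Parseval's identity gives $\sum_t|A(t)|^2=\ell u$ and $\sum_t|\Gamma(t)|^2=\ell h$. Since $\Gamma$ is constant on the cosets of $H$, we have $|\Gamma(t)|\le\sqrt\ell$ for $t\ne0$.

Let $j\not\equiv0\pmod\ell$. The number of triples $(v,v',g)\in[1,u]^2\times H$ with $v+v'\equiv jg\pmod\ell$ is
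$$
\frac1\ell\sum_{t=0}^{\ell-1}A(t)^2\,\Gamma(tj)\ge\frac{u^2h}{\ell}-u\sqrt\ell>0.
$$
Hence the coset of $j$ contains an element of $[2,2u]$, and $2u\le\eta\ell$.
\end{proof}

\begin{example}
The following examples illustrate the two lemmas.
\begin{itemize}
\item Let $r=6$ and $s=3$. The integer $b^4+b^2+1$ has evenly spaced digits and is a coset leader modulo $b^6-1$. Lemma~\ref{lem-weight} gives the bound $3b^4$.
\item Let $p=2$ and $\ell=47$. The nonzero cosets are the squares and the nonsquares modulo $47$. Their leaders are $1$ and $5$, so this prime serves for every $\eta\ge5/47$.
\end{itemize}
\end{example}

\section{Linear codes from an iterated trinomial}\label{sec-outer}

Throughout this section, $b$ is a power of $p$, $r\ge2$, $Q=b^r$ and $B=b^{r-1}$. Let $z$ be an indeterminate and put
$$
\phi(X)=X^{Q}+zX^{B}-X,\qquad\psi(X)=X^Q-X.
$$
We write $\phi^{(m)}$ and $\psi^{(m)}$ for the $m$-th iterates of these polynomials, with $\phi^{(0)}=\psi^{(0)}=X$. Both iterates are monic of degree $Q^m$, are $\gf(b)$-linear, and have derivative $(-1)^m$.

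For $f\in\F[[z]]$, let $\bar f$ denote the constant term of $f$. The reduction of $\phi^{(m)}$ modulo $z$ is the separable polynomial $\psi^{(m)}$. By Hensel's lemma, the set $V_m$ of roots of $\phi^{(m)}$ lies in $\F[[z]]$, and $u\mapsto\bar u$ is a bijection from $V_m$ to the set of roots of $\psi^{(m)}$. In particular, every nonzero $u\in V_m$ is a unit of $\F[[z]]$.

The set $V_m$ is a $\gf(b)$-space of dimension $rm$. The map $\phi$ is linear on it, its $m$-th power is zero, and its kernel $V_1$ has dimension $r$ when $m\ge1$. Hence $\phi$ has exactly $r$ Jordan blocks on $V_m$, each of size $m$. We call $u_1,\ldots,u_r$ \emph{generators} of $V_m$ if the elements $\phi^{(i)}(u_j)$ with $0\le i<m$ and $1\le j\le r$ form a basis.

For $m\ge1$ define
$$
K_m=\F(z)(V_m)\subseteq\F((z)),\qquad G_m=\mathrm{Gal}(K_m/\F(z)),\qquad N_m=|G_m|.
$$
The group $G_m$ acts faithfully on $V_m$ by $\gf(b)$-linear maps that commute with $\phi$. We fix an extension of the degree function of $\F(z)$ to $K_m$ and denote it by $\deg$. Thus $-\deg$ is a valuation, and its values on $K_m^*$ lie in $\frac1e\mathbb Z$ for some positive integer $e\le N_m$. Put $\xi=-1/(B-1)$, so that $1+B\xi=\xi$.

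\begin{lemma}\label{lem-degree}
Every nonzero $u\in V_m$ satisfies $\deg u\ge\xi$, and $1/u$ is integral over $\F[z]$.
\end{lemma}

\begin{proof}
Suppose $\deg u<\xi$. Then $Q\deg u<\deg u$ and $1+B\deg u<\deg u$, so $\deg\phi(u)=\deg u$. Repeating this argument gives $\deg\phi^{(m)}(u)=\deg u$, which contradicts $\phi^{(m)}(u)=0$.

The polynomial $\phi^{(m)}(X)/X$ has coefficients in $\F[z]$ and constant term $\pm1$. Its reciprocal polynomial therefore gives an integral equation for $1/u$.
\end{proof}

\begin{lemma}\label{lem-growth}
We have $N_m\to\infty$ and $N_m\le N_{m+1}\le Q^rN_m$.
\end{lemma}

\begin{proof}
The field $K_{m+1}$ is obtained from $K_m$ by adjoining $r$ generators of $V_{m+1}$. Each generator $u$ is a root of $\phi(X)-\phi(u)\in K_m[X]$, which has degree $Q$. This proves the two inequalities.

The Newton polygon of $\phi(X)/X$ shows that $V_1$ contains elements of degree $\xi$ and of degree $D_1=1/(Q-B)$. Suppose $w\in V_{i}$ has degree $D$, where $i<m$ and $\xi<D\le1$. The upper convex hull of the points $(0,D)$, $(1,0)$, $(B,1)$, $(Q,0)$ has the segment from $(0,D)$ to $(B,1)$ as an edge. Hence $\phi(X)-w$ has a root in $V_{i+1}$ of degree
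$$
\frac{D-1}{B}=\xi+\frac{D-\xi}{B}.
$$
By induction, $V_m$ contains an element of degree $\xi+(D_1-\xi)/B^{m-1}$. Two distinct degrees in $K_m$ differ by at least $1/N_m$. Therefore $N_m\ge B^{m-1}/(D_1-\xi)$.
\end{proof}

Let $W_m\subseteq K_m$ be the $\F$-span of all elements $1/(v_1v_2\cdots v_r)$ with $v_1,\ldots,v_r\in V_m\setminus\{0\}$. For a polynomial $f$ over $\F$ in the elements $1/v$, every conjugate $\sigma(f)$ lies in $\F[[z]]$, and we define
$$
\ev(f)=\left(\overline{\sigma(f)}\right)_{\sigma\in G_m}\in\F^{N_m}.
$$
The map $\ev$ is $\F$-linear and sends products to componentwise products. The code studied in this section is
$$
\A_m=\ev(W_m)\cap\gf(Q)^{N_m}.
$$

\begin{lemma}\label{lem-dim}
The code $\A_m$ has dimension at least $N_m/Q^r$ over $\gf(Q)$.
\end{lemma}

\begin{proof}
Let $v\in V_m$ be nonzero and put $v'=v+\phi(v)\in V_m$. For every $\sigma\in G_m$,
$$
\overline{\sigma(v')}=\overline{\sigma(v)}+\psi\big(\overline{\sigma(v)}\big)=\overline{\sigma(v)}^{\,Q}.
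$$
Hence $v'\ne0$ and $\ev(1/v)^Q=\ev(1/v')$. It follows that $\ev(W_m)$ is closed under the componentwise $Q$-th power. Its generator matrix in reduced row echelon form is unique, and so has entries in $\gf(Q)$. Therefore $\dim_{\gf(Q)}\A_m=\dim_\F\ev(W_m)$.

Let $P$ be the group of all $\gf(b)$-linear bijections of $V_m$ that commute with $\phi$ and fix $V_1$ pointwise. Fix generators $u_1,\ldots,u_r$ of $V_m$. A linear map $\pi$ that commutes with $\phi$ is determined by the images $\pi(u_j)$, and these may be chosen freely. It fixes $V_1$ pointwise if and only if $\pi(u_j)\in u_j+V_{m-1}$ for all $j$. In that case it is bijective, because a nonzero $\phi$-invariant kernel would contain a nonzero element of $V_1$. Hence $|P|=|V_{m-1}|^r$, and $P$ is a $p$-group.

For $\pi\in P$ put $\Phi(\pi)=\prod_{j=1}^r1/\overline{\pi(u_j)}$. Taking the logarithmic derivative of $\psi^{(m-1)}(X)=\prod_{v\in V_{m-1}}(X+\bar v)$, and noting that $u_j\notin V_{m-1}$, we obtain
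$$
\sum_{\pi\in P}\Phi(\pi)=\prod_{j=1}^r\ \sum_{v\in V_{m-1}}\frac1{\bar u_j+\bar v}=\prod_{j=1}^r\frac{(-1)^{m-1}}{\psi^{(m-1)}(\bar u_j)}\ne0.
$$
By Lemma~\ref{lem-pgroup}, the matrix $(\Phi(\sigma\pi))_{\sigma,\pi\in P}$ is invertible. Its rows with $\sigma\in G_m\cap P$ therefore form a submatrix of rank $|G_m\cap P|$. Column $\pi$ of this submatrix is the restriction of $\ev\big(1/\prod_j\pi(u_j)\big)$ to the coordinates in $G_m\cap P$. Hence $\dim_\F\ev(W_m)\ge|G_m\cap P|$.

Finally, $G_m\cap P$ is the kernel of the restriction map $G_m\to\GL(V_1)$, and $|\GL(V_1)|\le b^{r^2}=Q^r$. This gives the stated bound.
\end{proof}

We can now bound the number of zeros of a power sum of codewords. The bound depends only on the digit sum of the exponent.

\begin{theorem}\label{thm-power}
Let $\lambda_\ba\in\gf(p)$ for $\ba\in\A_m$, and put $\mathbf M_e=\sum_{\ba\in\A_m}\lambda_\ba\,\ba^e$. Suppose $0\le e\le Q-2$ and $w_b(e)\le b$. Then either $\mathbf M_e=\bzero$, or at most $2r\,b^{\,2-r/b}N_m$ entries of $\mathbf M_e$ are zero.
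\end{theorem}

\begin{proof}
The vector $\mathbf M_0$ is constant, so we may assume $e\ge1$ and $\mathbf M_e\ne\bzero$. Let $E\equiv eb^i\pmod{Q-1}$ be the coset leader of $e$. By Lemma~\ref{lem-weight}, $1\le E\le b^{\,r+1-r/b}$. Since the coefficients $\lambda_\ba$ lie in $\gf(p)$ and the entries of each $\ba$ lie in $\gf(Q)$, we have $\mathbf M_E=\mathbf M_e^{\,b^i}$. Thus $\mathbf M_E$ and $\mathbf M_e$ have the same zero entries.

Choose $f_\ba\in W_m$ with $\ev(f_\ba)=\ba$, and put $f=\sum_\ba\lambda_\ba f_\ba^E$. Then $\ev(f)=\mathbf M_E$, so $f\ne0$. Every conjugate of $f$ is an $\F$-linear combination of products of $rE$ elements $1/v$ with $v\in V_m\setminus\{0\}$. By Lemma~\ref{lem-degree}, every conjugate is integral over $\F[z]$ and has degree at most $rE/(B-1)$. Hence the norm $\prod_{\sigma\in G_m}\sigma(f)$ is a nonzero polynomial in $z$ of degree at most $rEN_m/(B-1)$.

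All factors of the norm lie in $\F[[z]]$, and each zero entry of $\ev(f)$ gives a factor that is divisible by $z$. Since $B-1\ge B/2$, the number of zero entries is at most
$$
\frac{rEN_m}{B-1}\le\frac{2r\,b^{\,r+1-r/b}}{b^{\,r-1}}\,N_m=2r\,b^{\,2-r/b}N_m.
$$
This completes the proof.
\end{proof}

\section{Codes over the $\ell$-th roots of unity}\label{sec-roots}

In this section we turn $\A_m$ into a nonlinear code over an alphabet of size $\ell$. Its key property is that a formal linear combination of its codewords cancels either in all coordinates or in very few.

Fix $0<\eta<1/2$. We choose the following data, none of which depends on $m$.
\begin{itemize}
\item $\ell$ is a prime as in Lemma~\ref{lem-prime}, and $U\subseteq\F$ is the group of $\ell$-th roots of unity.
\item $b=p^{\ord_\ell(p)}$ and $t=(b-1)/\ell$. Note that $p\nmid t$.
\item $r\ge2$ is so large that $2r\,b^{\,2-r/b}\le\eta$, and $Q=b^r$.
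\item $\tr(Y)=Y+Y^b+\cdots+Y^{b^{r-1}}$. This polynomial induces the trace from $\gf(Q)$ to $\gf(b)$.
\item $\nu\in\gf(b)$ is such that $X^2+X+\nu$ has no root in $\gf(b)$. It exists because the map $c\mapsto c^2+c$ takes the same value at $0$ and $-1$, and so is not onto.
\end{itemize}
The polynomial $\chi(X)=(X^2+X+\nu)^t$ maps $\gf(b)$ into $U$. Let $I_m=G_m\times\gf(Q)$. For $\ba=(a_x)_{x\in G_m}\in\A_m$, define a word $\bh_\ba\in U^{I_m}$ by
$$
\bh_\ba(x,y)=\chi(\tr(ya_x)).
$$
Given $\lambda=(\lambda_\ba)\in\gf(q)^{\A_m}$ and $i\in I_m$, define $Z_i^\lambda\in\gf(q)^U$ by
\begin{equation}\label{eq-Z}
Z_i^\lambda(\zeta)=\sum_{\ba:\ \bh_\ba(i)=\zeta}\lambda_\ba,\qquad\zeta\in U.
\end{equation}

\begin{theorem}\label{thm-roots}
The following hold for every $m\ge1$.
\begin{itemize}
\item[(a)] The words $\bh_\ba$ with $\ba\in\A_m$ are pairwise distinct.
\item[(b)] For every $\lambda\in\gf(q)^{\A_m}$, either $Z_i^\lambda=\bzero$ for all $i\in I_m$, or $Z_i^\lambda\ne\bzero$ for at least $(1-3\eta)|I_m|$ indices $i$.
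\end{itemize}
\end{theorem}

\begin{proof}
Let $0\le j\le\eta\ell$. The polynomial $\chi(X)^j$ has degree $s=2jt\le2\eta(b-1)<b-1$. Write
\begin{equation}\label{eq-expand}
\chi(\tr(Y))^j=\sum_e\gamma_{j,e}Y^e.
\end{equation}
Every exponent that occurs in (\ref{eq-expand}) has the form $e=\sum_{i=0}^{r-1}e_ib^i$ with $e_i\ge0$ and $\sum_ie_i\le s$. Since $s<b-1$, the $e_i$ are the digits of $e$, and
\begin{equation}\label{eq-exponents}
w_b(e)<b,\qquad e\le s\,b^{r-1}\le2\eta Q,\qquad e\le Q-2.
\end{equation}

(a) The value $j=1$ is allowed because $1$ is a coset leader modulo $\ell$, and $\gamma_{1,1}=t\nu^{t-1}\ne0$. For fixed $x$, the function $y\mapsto\bh_\ba(x,y)$ is given by a polynomial of degree less than $Q$. Its linear coefficient is $\gamma_{1,1}a_x$. Hence $\bh_\ba$ determines $\ba$.

(b) Expand $\lambda$ in a basis of $\gf(q)$ over $\gf(p)$. The vector $Z_i^\lambda$ is nonzero if and only if the corresponding vector is nonzero for at least one component of $\lambda$. So we may assume that all $\lambda_\ba$ lie in $\gf(p)$. For $j\ge0$ put
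$$
T_j(i)=\sum_{\zeta\in U}Z_i^\lambda(\zeta)\,\zeta^j=\sum_{\ba\in\A_m}\lambda_\ba\,\bh_\ba(i)^j.
$$
This sum depends only on $j\bmod\ell$, and $T_{pj}(i)=T_j(i)^p$.

Suppose $Z_{i_0}^\lambda\ne\bzero$ for some $i_0$. The Vandermonde matrix $(\zeta^j)$, with $\zeta\in U$ and $j\in[0,\ell-1]$, is invertible. Hence $T_j(i_0)\ne0$ for some $j$. We may replace $j$ by its $p$-cyclotomic coset leader modulo $\ell$, and then $j\le\eta\ell$ by the choice of $\ell$. From (\ref{eq-expand}) we get
\begin{equation}\label{eq-T}
T_j(x,y)=\sum_e\gamma_{j,e}\,\mathbf M_e(x)\,y^e,
\end{equation}
where $\mathbf M_e(x)$ is the entry at $x$ of the vector $\mathbf M_e$ of Theorem~\ref{thm-power}. Since $T_j(i_0)\ne0$, there is an $e$ with $\gamma_{j,e}\ne0$ and $\mathbf M_e\ne\bzero$.

By (\ref{eq-exponents}), Theorem~\ref{thm-power} and the choice of $r$, we have $\mathbf M_e(x)\ne0$ for at least $(1-\eta)N_m$ values of $x$. For each such $x$, the right-hand side of (\ref{eq-T}) is a nonzero polynomial in $y$ of degree at most $2\eta Q$. Therefore $T_j(i)\ne0$ for at least
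$$
(1-\eta)(1-2\eta)N_mQ\ge(1-3\eta)|I_m|
$$
indices $i$. At each of these indices $Z_i^\lambda\ne\bzero$.
\end{proof}

\section{Linear codes with exponentially large lists}\label{sec-lists}

Two independent random vectors whose entries have distribution $\mu$ are at relative distance about $1-\|\mu\|^2$. The next theorem shows that a coset of a linear code with almost this relative distance can contain exponentially many vectors of composition $\mu$.

\begin{theorem}\label{thm-coset}
Let $\mu$ be a probability distribution on $\gf(q)$ with rational values, and let $0<\delta<1-\|\mu\|^2$. Then there are constants $c,R_0>0$ and linear codes $\C_1,\C_2,\ldots$ over $\gf(q)$, of lengths $n_1,n_2,\ldots$, with the following properties.
\begin{itemize}
\item[(a)] $n_m\to\infty$ and $n_m\le n_{m+1}\le R_0n_m$.
\item[(b)] $\C_m$ has relative distance at least $\delta$.
\item[(c)] Some coset of $\C_m$ contains at least $2^{cn_m}$ vectors of composition $\mu$.
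\end{itemize}
\end{theorem}

\begin{proof}
Choose $0<\eta<1/3$ with $(1-3\eta)(1-\|\mu\|^2)\ge\delta$, and use the notation of Section~\ref{sec-roots}. Let $D$ be a common denominator of the values of $\mu$. Let $g:[1,D]\to\gf(q)$ take each value $v$ exactly $\mu(v)D$ times. Since $\|\mu\|^2<1$, the map $g$ is not constant.

Let $\Omega$ be the set of all maps $\omega:U\to[1,D]$. If $\omega$ is uniformly distributed on $\Omega$, then the random variables $g(\omega(\zeta))$ with $\zeta\in U$ are independent and have distribution $\mu$. For $\ba\in\A_m$, define $\bw_\ba\in\gf(q)^{I_m\times\Omega}$ by
$$
\bw_\ba(i,\omega)=g\big(\omega(\bh_\ba(i))\big),
$$
and put
$$
\C_m=\Big\{\sum_{\ba\in\A_m}\lambda_\ba\bw_\ba\ :\ \lambda_\ba\in\gf(q),\ \sum_{\ba\in\A_m}\lambda_\ba=0\Big\}.
$$
This is a linear code of length $n_m=N_mQD^\ell$. Property (a) follows from Lemma~\ref{lem-growth}, with $R_0=Q^r$.

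Each $\bw_\ba$ has composition $\mu$ and lies in the coset $\bw_\bzero+\C_m$. These vectors are pairwise distinct, by Theorem~\ref{thm-roots}(a) and because $g$ is not constant. By Lemma~\ref{lem-dim}, their number is at least $2^{N_m/Q^r}$. Hence (c) holds with $c=1/(Q^{r+1}D^\ell)$.

It remains to prove (b). Let $\mathbf v=\sum_\ba\lambda_\ba\bw_\ba$ be a nonzero codeword, where $\sum_\ba\lambda_\ba=0$. By (\ref{eq-Z}),
\begin{equation}\label{eq-word}
\mathbf v(i,\omega)=\sum_{\zeta\in U}Z_i^\lambda(\zeta)\,g(\omega(\zeta)).
\end{equation}
Thus not all $Z_i^\lambda$ are zero. By Theorem~\ref{thm-roots}(b), at least $(1-3\eta)|I_m|$ of them are nonzero.

Fix an index $i$ with $Z_i^\lambda\ne\bzero$. The entries of $Z_i^\lambda$ add up to $\sum_\ba\lambda_\ba=0$, so at least two of them are nonzero. Call these $\alpha_1=Z_i^\lambda(\zeta_1)$ and $\alpha_2=Z_i^\lambda(\zeta_2)$. Fix the values of $\omega$ outside $\{\zeta_1,\zeta_2\}$, and let $\beta$ be the sum of the corresponding terms of (\ref{eq-word}). The conditional probability that $\mathbf v(i,\omega)=0$ is
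$$
\sum_{v\in\gf(q)}\mu(v)\,\mu\!\left(-\frac{\beta+\alpha_1v}{\alpha_2}\right)\le\|\mu\|^2.
$$
Here we used the Cauchy--Schwarz inequality and the fact that $v\mapsto-(\beta+\alpha_1v)/\alpha_2$ permutes $\gf(q)$. Therefore $\mathbf v$ has weight at least $(1-3\eta)(1-\|\mu\|^2)n_m\ge\delta n_m$.
\end{proof}

We now prove that the condition on $\delta$ in Lemma~\ref{lem-Johnson} cannot be weakened for linear codes.

\begin{theorem}\label{thm-recovery}
Let $1\le L<q$, $0\le\rho\le1-L/q$ and $0<\delta<\Delta_{q,L}(\rho)$. There is a constant $c>0$ such that, for every sufficiently large $n$, there exist a linear code $\C$ of length $n$ over $\gf(q)$ and subsets $S_1,\ldots,S_n$ of $\gf(q)$ of size $L$ with the following properties.
\begin{itemize}
\item[(a)] $\C$ has relative distance at least $\delta$ and rate at least $1-H_q(\delta)$.
\item[(b)] At least $2^{cn}$ codewords of $\C$ are $\rho$-close to $S_1,\ldots,S_n$.
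\end{itemize}
\end{theorem}

\begin{proof}
Choose a rational number $\rho'$ with $0\le\rho'\le\rho$ and a real number $\delta'$ with $\delta<\delta'<\Delta_{q,L}(\rho')$. Fix a set $S\subseteq\gf(q)$ of size $L$. Let $\mu$ take the value $(1-\rho')/L$ on $S$ and the value $\rho'/(q-L)$ outside $S$. Then $1-\|\mu\|^2=\Delta_{q,L}(\rho')$.

Apply Theorem~\ref{thm-coset} to $\mu$ and $\delta'$. This gives constants $c',R_0$, codes $\C_m$ and cosets $\bw+\C_m$, where $\bw=(w_i)$ depends on $m$. Subtracting $\bw$, we see that at least $2^{c'n_m}$ codewords of $\C_m$ are $\rho$-close to the sets $S-w_i$.

Fix an integer $\kappa$ with $(1-1/\kappa)\delta'\ge\delta$. For large $n$, let $m$ be the largest index with $n_m\le n/\kappa$. Then $n_m>n/(\kappa R_0)$. Repeat every codeword of $\C_m$ exactly $\lfloor n/n_m\rfloor$ times and append zeros up to length $n$. Fewer than $n/\kappa$ zeros are appended, so the new code has minimum distance at least $\delta n$.

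Repeat the sets $S-w_i$ in the same way. In the appended coordinates, use any set of size $L$ that contains $0$. Then (b) holds with $c=c'/(\kappa R_0)$. Since $\delta<\theta$, Lemma~\ref{lem-super}(a) allows us to enlarge the code so that (a) holds as well.
\end{proof}

The case $L=1$ answers the question raised in Section~\ref{sec-intro}.

\begin{theorem}\label{thm-main}
Let $q$ be a prime power, $0<\delta<1-1/q$ and $\rho>0$.
\begin{itemize}
\item[(a)] If $\rho<J_q(\delta)$, then $\Lambda_q(n,\delta,\rho)$ is bounded independently of $n$.
\item[(b)] If $\rho>J_q(\delta)$, then there is a constant $c>0$ such that $\Lambda_q(n,\delta,\rho)\ge2^{cn}$ for all sufficiently large $n$. Lists of this size occur in linear codes of rate at least $1-H_q(\delta)$.
\end{itemize}
\end{theorem}

\begin{proof}
Since $J_q(\delta)<\theta$, we may assume $\rho\le\theta$. By (\ref{eq-Delta}), we have $\Delta_{q,1}(\rho)<\delta$ in case (a) and $\Delta_{q,1}(\rho)>\delta$ in case (b). Part (a) is then the Johnson bound of Lemma~\ref{lem-Johnson}, and part (b) follows from Theorem~\ref{thm-recovery} with $L=1$.
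\end{proof}

\begin{example}
Let $\epsilon>0$ be small and let $n$ be large. Theorems~\ref{thm-recovery} and~\ref{thm-main} give the following codes of length $n$.
\begin{itemize}
\item Let $q=2$ and $\delta=0.18$. There is a linear code of rate greater than $0.31$ and relative distance at least $\delta$ with $2^{\Omega(n)}$ codewords in a ball of radius $(0.1+\epsilon)n$.
\item Let $q=3$ and $\delta=1/2$. There is a linear code of relative distance at least $\delta$ with $2^{\Omega(n)}$ codewords in a ball of radius $(1/3+\epsilon)n$.
\item Let $q$ be any odd prime, $L=2$ and $\rho=0$. There is a linear code of relative distance at least $1/2-\epsilon$ with $2^{\Omega(n)}$ codewords in a product of $n$ sets of size two.
\end{itemize}
By Lemma~\ref{lem-Johnson}, in each case the number of codewords is bounded if $\epsilon$ is replaced by $-\epsilon$.
\end{example}

The first corollary replaces the factor $2/3$ of \cite{DMS} by $1/2$, over every finite field. The factor $1/2$ is optimal, because a ball of radius less than $d/2$ contains at most one codeword.

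\begin{corollary}\label{cor-half}
For every prime power $q$ and every $\gamma>1/2$, there is an asymptotically good family of $[n,k,d]$ linear codes over $\gf(q)$ with $2^{\Omega(n)}$ codewords in a ball of radius $\gamma d$.
\end{corollary}

\begin{proof}
Since $J_q(\delta)/\delta\to1/2$ as $\delta\to0$, there is a $\delta\in(0,\theta)$ with $J_q(\delta)<\gamma\delta$. Apply Theorem~\ref{thm-main}(b) with $\rho=\gamma\delta$.
\end{proof}

For MDS codes of rate $R$, the Johnson bound gives bounded lists at every relative radius below $1-\sqrt R$, whatever the field. The second corollary shows that the MDS property alone gives nothing more.

\begin{corollary}\label{cor-MDS}
Let $p$ be a prime, $0<R<1$ and $\rho>1-\sqrt R$. There is a constant $c>0$ such that, for every sufficiently large $n$, some linear MDS code of length $n$ and dimension $\lfloor Rn\rfloor+1$ over a finite field of characteristic $p$ has at least $2^{cn}$ codewords in a ball of radius $\rho n$.
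\end{corollary}

\begin{proof}
Put $\delta=1-R$. As $q\to\infty$, we have $J_q(\delta)\to1-\sqrt R$. Fix a power $q$ of $p$ with $\delta<1-1/q$ and $J_q(\delta)<\rho$, and take the code given by Theorem~\ref{thm-main}(b). Extend its scalars to a finite extension of $\gf(q)$ with at least $2^n$ elements. This does not change the minimum distance. By Lemma~\ref{lem-super}(b), the extended code is contained in an MDS code of dimension $n-\lceil\delta n\rceil+1=\lfloor Rn\rfloor+1$.
\end{proof}

\section{Summary and concluding remarks}\label{sec-final}

The results of this paper are as follows.
\begin{itemize}
\item For every finite field and every relative distance $0<\delta<1-1/q$, the Johnson radius is the exact threshold between bounded and exponential lists for linear codes (Theorem~\ref{thm-main}). This proves a strong form of the conjecture of \cite{GHSZ}, and the codes can be chosen to meet the Gilbert--Varshamov bound.
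\item The Johnson bound for list recovery is tight in the same sense, also over prime fields and also when no errors are allowed (Theorem~\ref{thm-recovery}). Both results follow from a statement about vectors of any given composition (Theorem~\ref{thm-coset}).
\item Asymptotically good linear codes can have exponential lists just above half their minimum distance (Corollary~\ref{cor-half}). MDS codes of rate $R$ can have exponential lists just above the relative radius $1-\sqrt R$ (Corollary~\ref{cor-MDS}).
\end{itemize}

The constant $c$ in our theorems is extremely small, and we have not tried to optimise it. Its true order as $\rho$ decreases to $J_q(\delta)$ remains open. The MDS codes of Corollary~\ref{cor-MDS} are defined over fields of exponential size, and our construction says nothing about Reed--Solomon codes. We do not know whether Corollary~\ref{cor-MDS} holds over fields whose size is polynomial in the length.

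\end{document}
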